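\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{discussion}[theorem]{Discussion}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker} \DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\rank}{rank}
\newcommand{\sHom}{\underline{\Hom}}
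\newcommand{\sExt}{\underline{\Ext}}

\begin{document}

\title[Frobenius pushforwards of smooth hypersurfaces]{Frobenius pushforwards of smooth hypersurfaces and their indecomposable summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper decomposes all Frobenius pushforwards $F_*^eR$, where $R$ is the homogeneous coordinate ring of an arbitrary smooth hypersurface of degree $d\geq 4$ in $\PP^{n-1}$, in characteristic $p\geq 7(n+d)$. Exactly $p^e$ indecomposable summands appear for the first time in $F_*^eR$, each of them once, and all other multiplicities are Frobenius splitting numbers. In particular, these rings never have finite $F$-representation type, even when the hypersurface is Fano. The method is to identify morphisms between the matrix factorizations of Frobenius pushforwards with differential operators of bounded order.
\end{abstract}

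\maketitle

\section{Introduction}

Let $R$ be a commutative ring of prime characteristic $p$. Restriction of scalars along the $e$-th power of the Frobenius map turns an $R$-module $M$ into an $R$-module $F_*^eM$. In this paper we determine how $F_*^eR$ breaks into indecomposable summands when $R$ is the homogeneous coordinate ring of a smooth hypersurface of degree at least four.

Following Smith and Van den Bergh \cite{SV}, $R$ has \emph{finite $F$-representation type} (FFRT) if only finitely many indecomposable modules occur as summands of the modules $F_*^eR$. This condition controls differential operators \cite{SV}, tight closure \cite{Y} and local cohomology \cite{TT}. Alhazmy and Katzman \cite{AK} presented $F_*^e(S/fS)$ by an explicit matrix factorization, and reduced FFRT for the hypersurface $f+uv$ to a condition on the powers of $f$. This leaves the question of which hypersurfaces have FFRT to begin with, and of what their summands are.

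The basic case is $R=K[x_1,\dots,x_n]/(f)$, where $f$ defines a smooth hypersurface $X\subset\PP^{n-1}$ of degree $d$. Quadrics have FFRT, and their decompositions were computed by Langer \cite{La} and Achinger \cite{Ac}. On a curve of genus at least two, Frobenius pushforwards of line bundles are stable \cite{LP,Sun}, hence indecomposable. Mallory \cite[Theorem 1.5]{Ma} ruled out FFRT for complete intersections of general type of dimension at least three, and for many Calabi--Yau varieties, by showing that their cones have no differential operators of negative degree. That argument cannot apply in the Fano range $d<n$: there $R$ is strongly $F$-regular for large $p$ \cite{FW}, so such operators exist \cite{Sm}. For Fano hypersurfaces the line bundles occurring in $F_*^e\cO_X$ are described in \cite[Theorem 4.17]{BILMP}, and computations for a cubic surface are reported in \cite[Example 5.6]{MS}.

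Our main result, Theorem \ref{main}, treats every smooth hypersurface with $n\geq3$, $d\geq 4$ and $p\geq 7(n+d)$. It gives pairwise non-isomorphic indecomposable modules $M_{i,a}$, for $i\geq0$ and $0\leq a<p^i$, such that $M_{0,0}=R$ and
\[
F_*^eR\;\cong\;\bigoplus_{i=0}^{e}\ \bigoplus_{a=0}^{p^i-1} M_{i,a}^{\oplus\,\sharp(F_*^{e-i}R,\,R)}\qquad\text{for all } e\geq0,
\]
where $\sharp(M,R)$ is the largest rank of a free summand of $M$. Thus, once $p$ is this large, a smooth hypersurface of degree $d\neq3$ has FFRT only if it is a hyperplane or a quadric. Cubics are not covered; see Remark \ref{cubic}.

The proof has two parts. In sections \ref{S:diff}--\ref{S:stable} we use the matrix factorization of \cite{AK} to show that a map of small degree between Frobenius pushforwards is, modulo maps through free modules, a differential operator whose order is bounded independently of $p$. In section \ref{S:summands} we show that such operators cannot decompose a non-free indecomposable summand of $F_*^eR$. Section \ref{S:main} combines the two statements in an induction on $e$, and section \ref{S:conseq} gives consequences for FFRT, for rings of differential operators and for the $F$-signature.

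Two ingredients have well-known origins. Working with Jordan blocks of tensor products of nilpotent operators goes back, in this subject, to Han and Monsky \cite{HM}. The vanishing in Lemma \ref{polar} and the use of Schur functors in section \ref{S:summands} are modeled on work in characteristic zero by Br\"uckmann and Rackwitz \cite{BR} and by H\"oring, Liu and Shao \cite[Theorem 1.3]{HLS}.

Unless we say otherwise, modules are finitely generated and $\Z$-graded, and maps between them preserve degrees. We write $M(j)_r=M_{j+r}$ and $M^*=\Hom_R(M,R)$, and we abbreviate maximal Cohen--Macaulay to MCM.

\section{Graded modules and matrix factorizations}

The following notation is in force for the rest of the paper.

\begin{notation}\label{N}
$K$ is an algebraically closed field of characteristic $p$, and $S=K[x_1,\dots,x_n]$ with $n\geq3$. The form $f\in S$ has degree $d\geq4$ and defines a smooth hypersurface $X\subset\PP^{n-1}$. We put $R=S/fS$, $\m=(x_1,\dots,x_n)R$, $f_i=\partial f/\partial x_i$ and $L=2(n+d)$. We assume that $p\geq7(n+d)$, so that $p-1>3L$.
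\end{notation}

\begin{discussion}\label{MF}
We recall some facts from \cite{Ei,Bu}. An MCM $R$-module $M$ has a minimal $S$-free resolution $0\to G_1\xrightarrow{\varphi}G_0\to M\to0$, and there is a map $\psi:G_0(-d)\to G_1$ such that $(\varphi,\psi)$ is a matrix factorization of $f$. The second syzygy $\Omega^2M$ over $R$ is $M(-d)$ with its free summands removed.

For MCM modules $M$ and $N$, let $\sHom(M,N)$ be the quotient of the graded module $\Hom_R(M,N)$ by the maps which factor through a free module. Put $\sExt^i(M,N)=\sHom(\Omega^iM,N)$ for $i\in\Z$. These modules form long exact sequences in both variables, and they agree with $\Ext^i_R(M,N)$ for $i>0$. They have finite length because $X$ is smooth, and
\begin{equation}\label{period}
\sExt^{i+2}(M,N)\cong\sExt^i(M,N)(d).
\end{equation}
The sheaves $\widetilde M$ and $\widetilde N$ are vector bundles on $X$. Since $N$ has depth $n-1$,
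\begin{equation}\label{sheaf}
H^i\bigl(X,\mathcal{H}om(\widetilde M,\widetilde N)(j)\bigr)=\Ext^i_R(M,N)_j\qquad\text{for }0\leq i\leq n-3.
\end{equation}
\end{discussion}

\begin{discussion}\label{delta}
Let $h(M)$ be the largest degree of a minimal generator of $M$, with $h(0)=-\infty$. For MCM modules $M$ and $N$ define
\[
\delta(M,N)=h(M)+h(N^*).
\]
Thus $\delta(R(a),R(a+j))=j$ and $\delta(M,N(j))=\delta(M,N)+j$. The minimal free cover of $M$, and the dual of the minimal free cover of $N^*$, give exact sequences of MCM modules
\begin{equation}\label{covers}
0\to\Omega M\to P\to M\to0,\qquad 0\to N\to P'\to\Omega^{-1}N\to0.
\end{equation}
Replacing $M$ by $P$, or $N$ by $P'$, does not change $\delta$. The matrix $\psi$ of Discussion \ref{MF} has no zero row, so $h(\Omega M)\leq h(G_1)\leq h(M)+d$. Hence replacing $M$ by $\Omega M$, or $N$ by $\Omega^{-1}N$, increases $\delta$ by at most $d$.
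\end{discussion}

\begin{discussion}\label{Phi}
Let $\Phi M$ be the summand $\bigoplus_rM_{pr}$ of $F_*M$, graded so that $M_{pr}$ has degree $r$. The functor $\Phi$ is exact, it preserves MCM modules, and $\widetilde{\Phi M}=F_*\widetilde M$. We have $(\Phi M)(j)=\Phi(M(pj))$, and as ungraded modules
\begin{equation}\label{sum}
F_*M=\bigoplus_{b=0}^{p-1}\Phi(M(b)).
\end{equation}
For $e\geq0$ and $a\in\Z$ we put $N_{e,a}=\Phi^e(R(a))$. Its sheaf is $F_*^e\cO_X(a)$.
\end{discussion}

\begin{lemma}\label{bounds}
Let $M$ be a summand of $N_{e,a}$ and let $\alpha=a/p^e$. Then:
\begin{enumerate}
\item[(a)] $M_r=0$ for $r<-\alpha$;
\item[(b)] $h(M)\leq n-\alpha$ and $h(M^*)\leq d+\alpha$;
\item[(c)] if $e\geq1$ and there is a non-zero map $M\to R(-r)$, then $r<n-d+1-\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $M=N_{e,a}$. Put $q=p^e$. Then $M_r=R_{a+rq}$, which gives (a).

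The module $M$ has the $S$-free resolution $G_1\xrightarrow{f}G_0$, where $(G_0)_r=S_{a+rq}$ and $(G_1)_r=S_{a-d+rq}$. The monomials with all exponents less than $q$ give bases. So $G_0$ is generated in degrees at most $n-\alpha$, and $G_1$ in degrees at least $-\alpha$. As $M^*=\Ext^1_S(M,S(-d))$ is a quotient of $\Hom_S(G_1,S(-d))$, this proves (b).

By Serre duality, $\Hom(M,R(-r))_0$ is dual to $H^{n-2}(X,\cO_X(a+q(r+d-n)))$. If this is non-zero then $a+q(r+d-n)\leq d-n<q$, which gives (c).
\end{proof}

\section{Differential operators on $X$}\label{S:diff}

We begin with a vanishing statement which bounds the order of a differential operator in terms of its degree.

\begin{lemma}\label{polar}
Let $k,b\geq0$. If $j<k(d-3)-b$, then
\[
H^0\bigl(X,\Sym^kT_X\otimes T_X^{\otimes b}(j)\bigr)=0.
\]
\end{lemma}

\begin{proof}
For $x\in X$ let $\ell_x\in S_1$ be an equation of the tangent hyperplane at $x$. For a three-dimensional subspace $W\subset S_1$ let $C_W=\{x\in X\mid \ell_x\in W\}$. This set is cut out in $X$ by $n-3$ equations, so it is non-empty and all its components have positive dimension.

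Consider the triples $(x,\zeta,W)$, where $\zeta\subset T^*_{X,x}$ is a line and $W$ contains the pencil of linear forms which vanish at $x$ and whose differential along $X$ lies in $\zeta$. These triples form an irreducible variety. It maps onto the Grassmannian of all $W$, because each $C_W$ is non-empty. For general $W$ the linear space $V(W)$ is transversal to $X$ by Bertini's theorem, and therefore does not meet $C_W$. So a general pair $(x,\zeta)$ belongs to a triple with $V(W)\cap C_W=\emptyset$.

Fix such a triple and an integral curve $C\subset C_W$ through $x$. The projection from $V(W)$ to $\PP^2$ is defined along $C$, and its vertical tangent bundle is $\cO(1)^{n-3}$. Along $C$ this bundle lies in $T_X$, by the definition of $C_W$. Since $\det T_X=\cO_X(n-d)$, we get an exact sequence
\[
0\to\cO_C(1)^{n-3}\to T_X|_C\to\cO_C(3-d)\to0,
\]
whose quotient map at $x$ is given by $\zeta$. A section $\sigma$ as in the statement induces a section of $T_X^{\otimes b}|_C\otimes\cO_C(j-k(d-3))$. This bundle is filtered by line bundles of negative degree, so it has no sections. Hence $\sigma(x)$, viewed as a vector-valued form of degree $k$ on $T^*_{X,x}$, vanishes on $\zeta$. As $(x,\zeta)$ is general, $\sigma=0$.
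\end{proof}

\begin{definition}
For MCM modules $M$ and $N$, let $\cD(M,N)$ be the space of $K$-linear differential operators $\widetilde M\to\widetilde N$ of order less than $p$.
\end{definition}

The symbol of an operator of order exactly $k$ is a non-zero section of $\mathcal{H}om(\widetilde M,\widetilde N)\otimes(\Sym^kT_X^*)^*$. For $k<p$ we identify the last factor with $\Sym^kT_X$ in the usual way, so that symbols multiply under composition. An operator of order less than $p$ commutes with $p$-th powers of functions, because $\operatorname{ad}(g^p)=\operatorname{ad}(g)^p$. Therefore
\[
\cD(M,N)\subset\Hom(F_*\widetilde M,F_*\widetilde N)=\Hom_R(\Phi M,\Phi N)_0 .
\]

\begin{corollary}\label{order}
Every non-zero element of $\cD(M,N)$ has order at most $\delta(M,N)$. In particular, $\cD(M,N)=0$ if $\delta(M,N)<0$.
\end{corollary}

\begin{proof}
The sequences (\ref{covers}) embed $\cD(M,N)$ in $\cD(P,P')$, preserving orders. So it is enough to treat an operator $\cO_X(a)\to\cO_X(a+j)$ of order $k<p$. Lemma \ref{polar}, applied to its symbol, gives $j\geq k(d-3)\geq k$.
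\end{proof}

The derivations $v_{il}=f_i\partial_l-f_l\partial_i$ kill $f$, so they act on $R$. They have degree $d-2>0$.

\begin{lemma}\label{lift}
Every MCM module $M$ carries operators $\nabla_{il}$ of degree $d-2$ with $\nabla_{il}(cu)=v_{il}(c)u+c\nabla_{il}(u)$ for $c\in R$ and $u\in M$.
\end{lemma}

\begin{proof}
Let $(\varphi,\psi)$ be the matrix factorization of $M$, and denote partial derivatives by subscripts. From $\varphi_i\psi+\varphi\psi_i=f_i$ and $\psi_l\varphi+\psi\varphi_l=f_l$ we get $v_{il}(\varphi)=\varphi\psi_i\varphi_l-\varphi_i\psi_l\varphi$. Hence
\[
(v_{il}+\varphi_i\psi_l)\circ\varphi=\varphi\circ(v_{il}+\psi_i\varphi_l),
\]
and $v_{il}+\varphi_i\psi_l$ descends to the cokernel of $\varphi$.
\end{proof}

On a free module of rank one we take $\nabla_{il}=v_{il}$. In general $\nabla_{il}$ induces operators $\widetilde M(j)\to\widetilde M(j+d-2)$ whose symbol is $v_{il}\in H^0(X,T_X(d-2))$.

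\section{The stable endomorphisms of $F_*(S/fS)$}\label{S:tate}

\begin{discussion}
Identify the $R$-module $F_*R$ with the $R^p$-module $R$. Its matrix factorization \cite[Section 4]{AK} is given by multiplication by $f$ and by $f^{p-1}$ on the free $S^p$-module $S$. Let $B=\Hom_{S^p}(S,R)$, with its natural grading, and define $t:B\to B$ by $t\phi=\phi\circ f$. Then $t^p=0$. The spaces $E^i_j=\sExt^i_{R^p}(R,R)_j$ satisfy
\begin{equation}\label{Eij}
\begin{gathered}
E^0_j=(\Ker t/\Ima t^{p-1})_j,\qquad E^{-1}_j=(\Ker t^{p-1}/\Ima t)_{j-(p-1)d},\\
E^{i-2}_j=E^i_{j-pd}.
\end{gathered}
\end{equation}
The $R$-module $B$ is free on the operators $\partial_1^{\beta_1}\cdots\partial_n^{\beta_n}$ with $0\leq\beta_i<p$. Filter it by order. The associated graded module is
\[
G=R[\xi_1,\dots,\xi_n]/(\xi_1^p,\dots,\xi_n^p),
\]
where each $\xi_i$ has order $1$ and degree $-1$. The map $t$ lowers order, and by the Leibniz rule it induces $\tau=\sum_if_i\,\partial/\partial\xi_i$ on $G$.
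\end{discussion}

We first treat a universal version of $\tau$.

\begin{lemma}\label{jordan}
Let $U=K[y_1,\dots,y_m,\xi_1,\dots,\xi_m]/(\xi_1^p,\dots,\xi_m^p)$ and $\tau'=\sum_iy_i\,\partial/\partial\xi_i$. In degree $r$ with respect to $y$ and degree $s$ with respect to $\xi$,
\begin{enumerate}
\item[(a)] $\Ker\tau'/\Ima\tau'^{\,p-1}$ vanishes unless $r\geq s$;
\item[(b)] $\Ker\tau'^{\,p-1}/\Ima\tau'$ vanishes unless $s-r\leq p-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_l$ be the part of total degree $l$ in $K[y,\xi]/(\xi^p)$. Then $U$ is the direct sum of the products $U_{l_1}\otimes\dots\otimes U_{l_m}$. If some $l_i\geq p-1$, then $U_{l_i}$ is a single Jordan block of size $p$. The product is then free over $K[\tau']/(\tau'^{\,p})$ and contributes to neither quotient.

Otherwise each $U_{l_i}$ is the tilting $SL_2$-module $\Sym^{l_i}K^2$. Here $\tau'$ acts as the positive root vector, and $r-s$ is the weight. The product is a direct sum of indecomposable tilting modules $T(c)$. For $c\geq p-1$ the module $T(c)$ is projective over the first Frobenius kernel \cite[II.E.7--E.8]{Ja}, so it is free over $K[\tau']/(\tau'^{\,p})$. For $0\leq c\leq p-2$ we have $T(c)=\Sym^cK^2$, which contributes the weight $c$ to (a) and the weight $-c$ to (b).
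\end{proof}

\begin{lemma}\label{symbols}
Let $\sigma\in G$ be homogeneous of order $k$ and degree $j$.
\begin{enumerate}
\item[(a)] If $\tau\sigma=0$ and $\sigma\notin\tau^{p-1}G$, then $j>-p$ and $2k\leq j+3(p-1)$.
\item[(b)] If $\tau^{p-1}\sigma=0$ and $\sigma\notin\tau G$, then $j>-2(p-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $f_i$ have no common zero on $X$. After a general linear change of variables, $f_1,\dots,f_{n-1}$ is a system of parameters of $R$. So $R$ is free over $K[f_1,\dots,f_{n-1}]$ on homogeneous elements $u$ of non-negative degree. Take $m=n-1$ and $y_i=f_i$ in Lemma \ref{jordan}. Then $G$ is the direct sum of the spaces $u\,\xi_n^c\,U$ with $0\leq c\leq p-1$, and $\tau=\tau'+f_n\,\partial/\partial\xi_n$. The second summand lowers $c$.

In case (a), change $\sigma$ modulo $\tau^{p-1}G$ so that its degree $c$ in $\xi_n$ is as small as possible. The coefficient of $\xi_n^c$ then lies in $\Ker\tau'$ but not in $\Ima\tau'^{\,p-1}$. By Lemma \ref{jordan}(a) it has a non-zero component with $r\geq s=k-c$. Thus
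\[
j\geq r(d-1)-s-c\geq 2s-c=2k-3c,
\]
and both inequalities follow.

In case (b), the same argument modulo $\tau G$ gives a component with $s-r\leq p-2$. Thus $j\geq r-s-c\geq-(2p-3)$.
\end{proof}

\begin{proposition}\label{tate}
The following hold.
\begin{enumerate}
\item[(a)] $E^0_j=0$ for $j\leq-p$. Every non-zero class in $E^0_j$ has a representative of order at most $(j+3(p-1))/2$.
\item[(b)] $E^{-1}_j=0$ for $j\leq(d-2)(p-1)$.
\item[(c)] If $\phi\in t^{p-1}B$ is non-zero, of order $k$ and of degree $j\leq(d-2)(p-1)$, then $j+k\geq(d-1)(p-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Represent a non-zero class in $E^0_j$ by an element $\phi$ of least order. Its symbol $\sigma$ satisfies $\tau\sigma=0$. If $\sigma=\tau^{p-1}\sigma'$ and $\chi\in B$ lifts $\sigma'$, then $\phi-t^{p-1}\chi$ has smaller order. So Lemma \ref{symbols}(a) applies to $\sigma$, and (a) follows.

Now let $j\leq(d-2)(p-1)$, and let $\chi\in B\setminus tB$ have degree $j-(p-1)d$. This degree is at most $-2(p-1)$. Changing $\chi$ modulo $tB$ does not change $t^{p-1}\chi$, so we may assume that $\chi$ has least order in its coset. Its symbol $\sigma$ is then not in $\tau G$, and $\tau^{p-1}\sigma\neq0$ by Lemma \ref{symbols}(b). Hence $t^{p-1}\chi\neq0$, which proves (b). Moreover $\tau^{p-1}\sigma$ is the symbol of $t^{p-1}\chi$. If its order is $k$, its coefficients have degree $j+k$, and they lie in $(f_1,\dots,f_n)^{p-1}$. This proves (c).
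\end{proof}

\section{Maps between Frobenius pushforwards as differential operators}\label{S:stable}

For MCM modules $M$ and $N$ we put
\[
E^i(M,N)=\sExt^i(\Phi M,\Phi N)_0 .
\]
By (\ref{sum}), $\sExt^i_{R^p}(M,N)_j$ is the direct sum of the spaces $E^i(M(a),N(a+j))$ for $0\leq a<p$. In particular, $E^i(R(a),R(a+j))$ is a summand of $E^i_j$, and $E^i(M,N(j))=0$ for $j\ll0$.

\begin{lemma}\label{free}
Let $a,j\in\Z$.
\begin{enumerate}
\item[(a)] A non-zero element of $\cD(R(a),R(a+j))$ of order $k$, with $j+k<2(p-1)$, has non-zero class in $E^0(R(a),R(a+j))$.
\item[(b)] If $j\leq L$, then $\cD(R(a),R(a+j))\to E^0(R(a),R(a+j))$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator is an $R^p$-linear map defined on $\bigoplus_rR_{a+pr}$. Extend it by zero in the other degrees to a map $\phi:R\to R$. Write $R[x_1^{-1}]=A[x_1^{\pm1}]$, where $A$ is the part of degree zero. On this ring $\phi$ is the tensor product of an operator of order $k$ on $A$ with
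\[
x_1^j\Bigl(1-\bigl(x_1\tfrac{d}{dx_1}-a\bigr)^{p-1}\Bigr).
\]
As $R$ is a domain, $\phi$ has order at most $k+p-1$ in $B$. Since $j+k+p-1<3(p-1)$, Proposition \ref{tate}(c) shows that $\phi\notin t^{p-1}B$.

(b) By Proposition \ref{tate}(a), a non-zero class is represented by a differential operator $\cO_X(a)\to\cO_X(a+j)$ whose exact order $k$ is at most $(j+3(p-1))/2$. Suppose that $k=p-1+b$ with $b\geq0$, so that $b\leq(j+p-1)/2$. The surjection $\Sym^{p-1}T_X^*\otimes(T_X^*)^{\otimes b}\to\Sym^kT_X^*$ turns the symbol into a non-zero section of $\Sym^{p-1}T_X\otimes T_X^{\otimes b}(j)$. Lemma \ref{polar} gives $j\geq p-1-b\geq(p-1-j)/2$. Thus $3j\geq p-1$, contrary to $j\leq L$. So $k<p-1$.
\end{proof}

\begin{lemma}\label{negative}
If $s\geq1$ and $\delta(M,N)\leq(d-2)(p-1)+(s-1)d$, then $E^{-s}(M,N)=0$.
\end{lemma}

\begin{proof}
Suppose first that $M$ and $N$ are free. The case $s=1$ is Proposition \ref{tate}(b). For $s=2$ we have $E^{-2}_j=E^0_{j-pd}$ with $j-pd\leq2-2p$, so Proposition \ref{tate}(a) applies. The other cases follow from (\ref{Eij}).

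Next let $M$ be free and $N$ arbitrary. By (\ref{covers}) and the first case, the connecting map $E^{-s-1}(M,\Omega^{-1}N)\to E^{-s}(M,N)$ is surjective. Its source again satisfies the hypothesis, by Discussion \ref{delta}. Repeating this $2l$ times, we see that $E^{-s}(M,N)$ is a quotient of a summand of
\[
E^{-s-2l}(M,N(ld))=E^{-s}(M,N(ld-lpd)).
\]
This space vanishes for large $l$.

Finally, for arbitrary $M$ the second case shows that $E^{-s-1}(\Omega M,N)\to E^{-s}(M,N)$ is surjective, and we conclude in the same way.
\end{proof}

\begin{theorem}\label{bridge}
Let $M$ and $N$ be MCM modules with $\delta(M,N)\leq L$. Then the natural map
\[
\cD(M,N)\longrightarrow\sHom(\Phi M,\Phi N)_0
\]
is bijective. Moreover, multiplication by $x_1$ is injective on $\sHom(\Phi M,\Phi N)_0$.
\end{theorem}

\begin{proof}
For free modules the map is injective whenever $\delta\leq L+d$, by Corollary \ref{order} and Lemma \ref{free}(a). It is surjective when $\delta\leq L$, by Lemma \ref{free}(b). Multiplication by $x_1$ sends the class of an operator $\phi$ to the class of $x_1^p\phi$. For each matrix entry of $x_1^p\phi$, degree plus order is at most $p+2L<2(p-1)$. So the last assertion also holds for free modules.

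In general, use (\ref{covers}). By Lemma \ref{negative}, $E^{-1}(\Omega M,N)$ and $E^{-1}(P,\Omega^{-1}N)$ vanish. Hence both maps in
\[
E^0(M,N)\to E^0(P,N)\to E^0(P,P')=\cD(P,P')
\]
are injective. This gives the last assertion. The natural map is injective because $\cD(M,N)\subset\cD(P,P')$.

Let $\phi\in\cD(P,P')$ be the image of a class $\gamma\in E^0(M,N)$. Continue (\ref{covers}) minimally to exact sequences $P_1\to P\to M$ and $N\to P'\to P''$ with $P_1$ and $P''$ free. The composites of $\phi$ with $P_1\to P$ and with $P'\to P''$ have zero stable class. As $\delta(P_1,P')$ and $\delta(P,P'')$ are at most $L+d$, these composites are zero. So $\phi$ comes from an element of $\cD(M,N)$, whose class must be $\gamma$.
\end{proof}

\section{Differential operators between summands of $F_*^e(R)$}\label{S:summands}

To iterate Theorem \ref{bridge} we must understand $\cD(M,N)$ when $M$ and $N$ are themselves summands of Frobenius pushforwards. The properties which we need are the following.

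\begin{definition}
A pair $(M,N)$ of MCM modules is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\sExt^i(M,N)_j=0$ whenever $di+2j<0$;
\item[(A2)] no non-zero element of $\sHom(M,N)_0$ is killed by $\m$;
\item[(A3)] $\Hom_R(M,N)_j=0$ for $j\leq\min\{-1,3-n\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{adm}
Let $M$ be a summand of $N_{e,a}$, where $e\geq1$, and let $\alpha=a/p^e$.
\begin{enumerate}
\item[(a)] If $r<n-d+1-\alpha$, then $(R(-r),M)$ is admissible.
\item[(b)] If $N$ is a summand of $N_{e',a'}$, where $e'\geq1$ and $a'/p^{e'}\leq\alpha$, then $(M,N)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only (A3) needs proof. If $M_{r+j}\neq0$, then $j\geq-\alpha-r>d-n-1\geq3-n$ by Lemma \ref{bounds}(a).

(b) We may take $M=\Phi M_0$ and $N=\Phi N_0$, where $M_0=N_{e-1,a}$ and $N_0=N_{e'-1,a'}$. Lemma \ref{bounds}(b) gives $\delta(M_0,N_0)\leq n+d$, so (A2) follows from Theorem \ref{bridge}.

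By (\ref{period}) it suffices to check (A1) for $i=0$ and $i=-1$. We have $\sExt^i(M,N)_j=E^i(M_0,N_0(pj))$ and $\delta(M_0,N_0(pj))\leq n+d+pj$. If $i=0$ and $j<0$, this bound is negative, and we apply Theorem \ref{bridge} and Corollary \ref{order}. If $i=-1$ and $2j<d$, then $j\leq d-3$. In this case $n+d+pj\leq(d-2)(p-1)$, and we apply Lemma \ref{negative}.

By (A1), a map $M\to N(j)$ with $j<0$ is a sum of composites $M\to R(-r)\to N(j)$. If such a composite is non-zero, Lemma \ref{bounds} gives $r<n-d+1-\alpha$ and $r+j\geq-\alpha$. Hence $j>3-n$, which proves (A3).
\end{proof}

Let $V$ be the vector space with basis $\partial_1,\dots,\partial_n$, and let $Q=(V\otimes\cO_X)/\cO_X(-1)$ be the restriction of $T_{\PP^{n-1}}(-1)$ to $X$. We write $\Sigma^\lambda$ for the Schur functor of a partition $\lambda$. The next resolution is of the kind used in \cite{BR,HLS}.

\begin{lemma}\label{resolution}
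Let $k\geq1$, and put $c_i=k(d-2)+i(d-1)$ and $\cT_i=\Sigma^{(k,k,1^i)}Q\otimes\cO_X(-c_i)$. There is an exact sequence
\[
0\to\cT_{n-3}\to\dots\to\cT_1\to\cT_0\to\Sym^kT_X\to0 .
\]
The image of $\Sigma^{(k,k)}V$ in $H^0(X,\Sym^kT_X\otimes\cO_X(c_0))$ is spanned by the products of $k$ of the $v_{il}$.
\end{lemma}

\begin{proof}
The surjection $Q\to\cO_X(d-1)$, $\partial_i\mapsto f_i$, has kernel $T_X(-1)$. On the Grassmann bundle of rank two quotients of $Q$, let $0\to\mathcal R\to Q\to\mathcal U\to0$ be the tautological sequence. The zero scheme of $\mathcal R\to\cO_X(d-1)$ is the bundle $Z=\PP(T_X(-1))$ of rank one quotients. Its codimension is $n-3=\rank\mathcal R$, and $\det\mathcal U|_Z=\cO_Z(1)\otimes\cO_X(d-1)$.

Tensor the Koszul resolution of $\cO_Z$ with $(\det\mathcal U)^k\otimes\cO_X(-c_0)$. Its $i$-th term becomes $(\det\mathcal U)^k\otimes\bigwedge^i\mathcal R\otimes\cO_X(-c_i)$. The weight $(k,k,1^i)$ is dominant. By Kempf's vanishing theorem \cite[II.4.5]{Ja}, this term has direct image $\cT_i$ on $X$ and no higher direct images. Pushing forward gives the sequence. Finally, $\Sigma^{(k,k)}V$ is spanned by products of $k$ Pl\"ucker coordinates $\partial_i\wedge\partial_l$, and these restrict to the $v_{il}$ on $Z$.
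\end{proof}

\begin{proposition}\label{generate}
Let $(M,N)$ be admissible. Every operator in $\cD(M,N)$ of order at most $L$ is a sum of operators $g\circ\nabla_{i_1l_1}\circ\dots\circ\nabla_{i_kl_k}$ with $k\geq0$ and $g\in\Hom_R(M,N)_{-k(d-2)}$.
\end{proposition}

\begin{proof}
Put $\cH=\mathcal{H}om(\widetilde M,\widetilde N)$. By induction on the order and the last assertion of Lemma \ref{resolution}, it suffices to show that
\[
H^0(\cH(-c_0))\otimes\Sigma^{(k,k)}V\longrightarrow H^0(\cH\otimes\Sym^kT_X)
\]
is surjective for $1\leq k\leq L$. In view of the resolution, this follows from the statements
\begin{enumerate}
\item[$(*)_0$] $H^0(\cH(-c_0))\otimes\Sigma^{(k,k)}V\to H^0(\cH\otimes\cT_0)$ is surjective;
\item[$(*)_i$] $H^i(\cH\otimes\cT_i)=0$, for $1\leq i\leq n-3$.
\end{enumerate}
Since $2k+i<p$, polynomial functors of degree $2k+i$ are semisimple. By Pieri's rule, $\Sigma^{(k,k,1^i)}$ is then a summand of each of the functors
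\[
\Sym^k\otimes\Sym^k\otimes{\textstyle\bigwedge^i}\qquad\text{and}\qquad({\textstyle\bigwedge^2})^{\otimes(k-1)}\otimes{\textstyle\bigwedge^{i+2}} .
\]
The Euler sequence gives exact sequences
\begin{gather}
0\to\Sym^{k-1}V(-1)\to\Sym^kV\to\Sym^kQ\to0,\label{r1}\\
0\to\cO_X(-r)\to V(1-r)\to\dots\to{\textstyle\bigwedge^r}V\to{\textstyle\bigwedge^r}Q\to0,\label{r2}\\
0\to{\textstyle\bigwedge^r}Q\to{\textstyle\bigwedge^{r+1}}V(1)\to{\textstyle\bigwedge^{r+2}}V(2)\to\cdots,\label{r3}
\end{gather}
where vector spaces stand for trivial bundles. We resolve to the left for small $i$ and to the right for large $i$.

\emph{Case 1: $2i\leq n-5$.} By (\ref{r1}) and (\ref{r2}), $\cT_i$ is a summand of a bundle with a left resolution whose $s$-th term, for $0\leq s\leq i+2$, is a sum of copies of $\cO_X(-c_i-s)$. In the hypercohomology spectral sequence, the contributions to $H^i$ come from the groups $H^{i+s}(\cH(-c_i-s))$. We must show that those with $i+s>0$ contribute nothing; the term $i=s=0$ gives the image in $(*)_0$. Since $i+s\leq n-3$, these groups are stable Ext groups by (\ref{sheaf}). We have
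\[
d(i+s)-2(c_i+s)=(d-2)(s-i-2k).
\]
So they vanish by (A1), except when $k=1$ and $s=i+2$.

When $k=1$, we use instead the resolution (\ref{r2}) of $\Sigma^{(1,1,1^i)}Q=\bigwedge^{i+2}Q$, which has the same twists. The contribution of $s=i+2$ is then a subquotient of the part of $H^{2i+2}(\cH(-(i+1)d))$ killed by $x_1,\dots,x_n$. By (\ref{period}) and (\ref{sheaf}), this is the part of $\sHom(M,N)_0$ killed by $\m$. It vanishes by (A2).

\emph{Case 2: $2i\geq n-4$.} By (\ref{r3}), $\cT_i$ is a summand of a bundle with a right resolution whose $s$-th term, for $s\geq0$, is a sum of copies of $\cO_X(k+s-c_i)$. So $H^i(\cH\otimes\cT_i)=0$ provided that $H^{i-s}(\cH(k+s-c_i))=0$ for $0\leq s\leq i$. For $s<i$ this follows from (\ref{sheaf}) and (A1), because
\[
d(i-s)+2(k+s-c_i)=-(d-2)(i+s)-2k(d-3)<0 .
\]
For $s=i$ it follows from (A3), because
\[
k+i-c_i=-k(d-3)-i(d-2)\leq-1-2i\leq\min\{-1,3-n\}.
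\]
This proves $(*)_i$, including the case $i=0$.
\end{proof}

\begin{proposition}\label{nil}
Let $M$ and $N$ be summands of $N_{e,a}$ and $N_{e',a'}$, where $e,e'\geq1$ and $0\leq a/p^e-a'/p^{e'}\leq n+d$. Suppose that $M$ has no free summand. Then for every $\phi\in\cD(M,N)$ there is an $R$-linear map $g_0:M\to N$ such that $\theta\circ(\phi-g_0)$ is nilpotent for all $\theta\in\cD(N,M)$.
\end{proposition}

\begin{proof}
By Lemma \ref{bounds}(b) and Corollary \ref{order}, $\phi$ and $\theta$ have order at most $L$. Expand $\phi$ by Lemma \ref{adm}(b) and Proposition \ref{generate}, and let $g_0$ be the sum of the terms with $k=0$. In the other terms $g$ has negative degree, so it factors through a free module by (A1). Thus $\phi-g_0$ is a sum of composites
\[
\widetilde M\xrightarrow{\ \nabla\ }\widetilde M(c)\xrightarrow{\ g'\ }\cO_X(-r)\xrightarrow{\ g''\ }\widetilde N ,
\]
where $c>0$, $\nabla$ is a product of operators $\nabla_{il}$, and $g'$ and $g''$ are non-zero and $R$-linear.

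Lemma \ref{bounds}(c), applied to $g'$, gives $r+c<n-d+1-a/p^e$. So $(R(-r),M)$ is admissible by Lemma \ref{adm}(a), and we can expand $\theta\circ g''$ by Proposition \ref{generate} as well. It follows that $\theta\circ(\phi-g_0)$ is induced by an operator of degree zero on $M$ of the form
\[
\Theta(u)=\sum_\nu\lambda_\nu(u)\,u_\nu .
\]
Here the sum is finite, the $u_\nu\in M$ are homogeneous, and each $\lambda_\nu:M\to R$ has degree $-\deg u_\nu$. It has the form $v\circ g'\circ\nabla$, where $v$ is a possibly empty product of the $v_{il}$.

Consider the operator $\lambda_{\nu\mu}(w)=\lambda_\nu(wu_\mu)$ on $R$, which has degree $\deg u_\mu-\deg u_\nu$. As $M$ has no free summand, $g'(M)\subset\m$. By the Leibniz rule, $\lambda_{\nu\mu}$ is therefore a combination of products of the $v_{il}$ with coefficients in $\m$. All such terms have positive degree. Hence $\lambda_{\nu\mu}=0$ unless $\deg u_\mu>\deg u_\nu$. The matrix $(\lambda_{\nu\mu})$ is thus nilpotent, and so is $\Theta$.
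\end{proof}

\section{The decomposition of $F_*^e(R)$}\label{S:main}

\begin{definition}
For $a\in\Z$ put $M_{0,a}=R(a)$. Define $M_{e+1,a}$ inductively by removing all free summands from $\Phi M_{e,a}$.
\end{definition}

By the Krull--Remak--Schmidt theorem for graded modules, $M_{e,a}$ is well defined up to isomorphism. It is a summand of $N_{e,a}$, and Discussion \ref{Phi} gives
\begin{equation}\label{shift}
M_{e,a}(1)\cong M_{e,a+p^e}.
\end{equation}

\begin{proposition}\label{indec}
Every $M_{e,a}$ is non-zero and indecomposable.
\end{proposition}

\begin{proof}
This is clear for $e=0$. Assume it for $M=M_{e,a}$. Since $\delta(M,M)\leq n+d$, Corollary \ref{order} shows that $\cD(M,M)$ is closed under composition. Theorem \ref{bridge} gives an isomorphism of non-zero rings
\[
\cD(M,M)\cong\sHom(M_{e+1,a},M_{e+1,a})_0 .
\]
In particular $M_{e+1,a}\neq0$. As $M_{e+1,a}$ has no free summand, a non-trivial decomposition of it would give a non-trivial idempotent in this ring. So it suffices to show that $\cD(M,M)$ is local.

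If $e=0$, then $\cD(M,M)=K$ by Corollary \ref{order}. Let $e\geq1$. By Proposition \ref{nil}, each $\phi\in\cD(M,M)$ differs from an element of $\End_R(M)_0$ by an element which generates a nil left ideal, and which therefore lies in the Jacobson radical. So $\cD(M,M)$ modulo its radical is a quotient of $\End_R(M)_0$. The latter ring is local because $M$ is indecomposable.
\end{proof}

\begin{proposition}\label{distinct}
If $M_{e,a}\cong M_{e',a'}$, then $e=e'$ and $a=a'$.
\end{proposition}

\begin{proof}
This is clear if $e$ or $e'$ is zero, since $M_{e,a}$ is free only for $e=0$. By induction it is enough to show that an isomorphism $M_{e+1,a}\cong M_{e'+1,a'}$ forces $M=M_{e,a}$ and $N=M_{e',a'}$ to be isomorphic.

Put $\alpha=a/p^e$ and $\alpha'=a'/p^{e'}$, and assume that $\alpha\geq\alpha'$. Lemma \ref{bounds}(b) gives
\[
\delta(M,N)\leq n+d-(\alpha-\alpha'),\qquad\delta(N,M)\leq n+d+(\alpha-\alpha').
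\]
We have $\sHom(\Phi M,\Phi N)_0\neq0$, so $\delta(M,N)\geq0$ by Theorem \ref{bridge} and Corollary \ref{order}. Hence $\alpha-\alpha'\leq n+d$ and $\delta(N,M)\leq L$. By Theorem \ref{bridge}, the given isomorphism and its inverse are the stable classes of operators $\phi\in\cD(M,N)$ and $\theta\in\cD(N,M)$. Their orders add up to at most $2L<p$. Applying the same theorem to $(M,M)$ and $(N,N)$, we get $\theta\phi=1$ and $\phi\theta=1$.

In particular $\Phi M\cong\Phi N$, so $M$ and $N$ have the same rank. If $e$ or $e'$ is zero, this rank is one. The product of the symbols of $\phi$ and $\theta$ is then non-zero, so both have order zero and $M\cong N$. If $e,e'\geq1$, take $g_0$ from Proposition \ref{nil}. Then $\theta g_0=1-\theta(\phi-g_0)$ is invertible, so $g_0$ is an isomorphism.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be as in Notation \ref{N}, and put $W_e=\bigoplus_{a=0}^{p^e-1}M_{e,a}$.
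\begin{enumerate}
\item[(a)] The modules $M_{e,a}$, for $e\geq0$ and $0\leq a<p^e$, are indecomposable and pairwise non-isomorphic as ungraded modules. The same holds for their $\m$-adic completions.
\item[(b)] For every $e\geq0$ there is an isomorphism of ungraded modules
\[
F_*^eR\cong\bigoplus_{i=0}^eW_i^{\oplus\,\sharp(F_*^{e-i}R,\,R)} .
\]
\item[(c)] The decomposition of $F_*^eR$ involves exactly $1+p+\dots+p^e$ different indecomposable modules if $R$ is $F$-pure, and exactly $p^e$ otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{indec} and \ref{distinct} and by (\ref{shift}), the modules in (a) are indecomposable as graded modules, and none is isomorphic to a shift of another. An indecomposable graded MCM module has an indecomposable completion, and two such modules have isomorphic completions only if they agree up to a shift \cite[Chapter 15]{Yo}. This proves (a).

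By (\ref{sum}) and (\ref{shift}), $F_*M_{i,a}$ is the sum of the modules $\Phi M_{i,a+bp^i}$ for $0\leq b<p$. Hence $F_*W_i$ is the sum of $W_{i+1}$ and a free module. Now (b) holds for $e=0$, as $W_0=R$. If it holds for $e$, then $F_*^{e+1}R$ is the sum of $\bigoplus_{i=0}^eW_{i+1}^{\oplus\,\sharp(F_*^{e-i}R,R)}$ and a free module. By (a), the first summand has no free summand even after completion. So the free module has rank $\sharp(F_*^{e+1}R,R)$, and (b) follows.

Finally, for $e\geq1$ the number $\sharp(F_*^eR,R)$ is positive if $R$ is $F$-pure and zero otherwise. This gives (c).
\end{proof}

In geometric terms, each $F_*\cO_X(a)$ is the sum of line bundles $\cO_X(j)$ and exactly one other indecomposable bundle. The same is true of the pushforward of any twist of that bundle, and so on.

\begin{remark}\label{cubic}
The proof does not cover $d=3$. For cubics the argument of Lemma \ref{symbols} only bounds the order by $j+2(p-1)$, and Lemma \ref{polar} gives no further restriction on it. We do not know whether Theorem \ref{main} holds for all smooth cubics of dimension at least two.
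\end{remark}

\section{Finite $F$-representation type and the $F$-signature}\label{S:conseq}

We keep Notation \ref{N}.

\begin{corollary}
None of the rings $R$, $K[\![x_1,\dots,x_n]\!]/(f)$ and
\[
K[\![x_1,\dots,x_n,u_1,v_1,\dots,u_s,v_s]\!]/(f+u_1v_1+\dots+u_sv_s),\qquad s\geq1,
\]
has FFRT. Moreover, the bundles $F_*^e\cO_X$ alone have infinitely many indecomposable summands, even up to twisting by $\cO_X(1)$.
\end{corollary}

\begin{proof}
Frobenius pushforward commutes with completion. So the second ring does not have FFRT, by Theorem \ref{main} and the Krull--Remak--Schmidt theorem, and neither does $R$. By \cite[Corollary 5.4]{AK}, over an algebraically closed field of odd characteristic the failure of FFRT passes from $f$ to $f+u_1v_1+\dots+u_sv_s$. For the last assertion, take the bundles $\widetilde{M_{e,0}}$.
\end{proof}

If $R$ is strongly $F$-regular, as it is for $d<n$ and large $p$, then it is a simple module over its ring $D(R)$ of $K$-linear differential operators \cite{Sm}. The ring $D(R)$ itself behaves differently.

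\begin{corollary}
The two-sided ideal of $D(R)$ generated by $\m$ is proper. In particular, $D(R)$ is not a simple ring.
\end{corollary}

\begin{proof}
The ring $D(R)$ is the increasing union of the rings $\End_{R^q}(R)=\End_R(F_*^eR)$, where $q=p^e$ \cite{SV}. So it suffices to show that $\m$ generates a proper ideal in each of them. The completion of $M_{e,0}$ has multiplicity one in the completion of $F_*^eR$. Hence the endomorphism ring of the latter, modulo its radical, has a factor which is a division ring. The induced homomorphism from $\End_{R^q}(R)$ to this division ring kills the central elements $x_i^q$, so it kills the $x_i$.
\end{proof}

Recall that the $F$-signature $\mathbb S(R)$ is the limit of $\sharp(F_*^eR,R)/p^{e(n-1)}$, which exists by \cite{Tu}. It is determined by the ranks of the indecomposable summands.

\begin{corollary}
With the convention $1/\infty=0$,
\[
\mathbb S(R)=\Bigl(\ \sum_{e\geq0}\ \sum_{a=0}^{p^e-1}\frac{\rank M_{e,a}}{p^{e(n-1)}}\Bigr)^{-1}.
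\]
\end{corollary}

\begin{proof}
Put $s_e=\sharp(F_*^eR,R)/p^{e(n-1)}$ and $w_e=\rank W_e/p^{e(n-1)}$. Comparing ranks in Theorem \ref{main}(b) gives $\sum_{i=0}^ew_is_{e-i}=1$. We have $0\leq s_e\leq1$ and $s_e\to\mathbb S(R)$. If $\sum w_i$ converges, dominated convergence gives $\mathbb S(R)\sum w_i=1$. If it diverges, Fatou's lemma gives $\mathbb S(R)=0$.
\end{proof}

\end{document}
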